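\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Lam}{\Lambda}
\newcommand{\Gam}{\Gamma}
\newcommand{\Dk}{{\mathcal D}}
\newcommand{\Yk}{{\mathcal Y}}
\newcommand{\Tk}{{\mathcal T}}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\pf}{\noindent{\sc Proof.} }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Local rules, linear repetitivity and substitutions]{Linearly Repetitive Delone Sets with Local Rules are Substitution Sets up to Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-periodic linearly repetitive Delone set which is determined by local rules is, after a small change of shape, locally equivalent to a primitive substitution Delone set. In the plane it is enough to assume that there are $O(R^2)$ clusters of radius $R$. In particular, the repetitive tilings of any aperiodic set of Wang tiles of quadratic complexity are generated by substitutions. Under a uniform Meyer condition we deduce the equivalence between pure point spectrum and inter model sets, with no substitution among the hypotheses.
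\end{abstract}

\maketitle

\section{Introduction}

\noindent Much of the structure theory of aperiodic point sets assumes that the set is generated by a substitution. A representative result is the theorem of Lee \cite{Lee}: a primitive substitution Delone set has pure point spectrum exactly when it is an inter model set, and both properties are detected by an algebraic coincidence. That paper ends by asking whether the equivalence extends to sets which are not assumed to come from a substitution. Some other hypothesis is needed, because there are repetitive pure point diffractive sets of finite local complexity which are not even Meyer sets \cite{KS}. The hypothesis suggested by physics is that the set is determined by local rules, as the ground state of a short-range interaction would be. This raises a question more basic than the one about diffraction. When do local rules force a substitution?

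The opposite passage is well understood. Under mild conditions, substitution tilings can be decorated so as to be enforced by local rules \cite{Mo}, \cite{GS}. From rules to substitutions, results have been obtained one tile set or one family at a time. Recent examples are the Jeandel--Rao tiles \cite{Lab} and the hat \cite{SMKG}, whose tilings become self-similar after the shapes of the tiles are changed (see \cite{BGS} and \cite{BGKMM}). For canonical projection tilings, local rules impose algebraic conditions on the slope (see \cite{Lev}, \cite{Le} and \cite{BF}). There can be no unconditional theorem, since minimal planar shifts of finite type can simulate every effective minimal one-dimensional subshift \cite{DR}.

What the classical examples have in common is linear repetitivity, which Lagarias and Pleasants \cite{LP} proposed as the definition of a perfectly ordered quasicrystal. We prove that this is enough. Write $N(R)$ for the number of clusters of radius $R$. The other terms are defined in Sec.\,\ref{prelim}.

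\medskip
\noindent Our main result is the following (see Th.\,\ref{main}).

\medskip
\noindent{\em {\bf Theorem A.} Let $\Lam$ be a non-periodic repetitive Delone multi-colour set in $\R^d$ which has finite local complexity and is determined by local rules. Then {\em (1)} and {\em (2)} below are equivalent, and for $d=2$ they are equivalent to {\em (3)}:
\begin{itemize}
\item[(1)] $\Lam$ is linearly repetitive;
\item[(2)] $N(R)=O(R^d)$ and $\Lam$ is repulsive;
\item[(3)] $N(R)=O(R^2)$.
\end{itemize}
When they hold, $\Lam$ is a primitive substitution Delone multi-colour set up to shape.}

\medskip
Quadratic growth is the slowest possible for a non-periodic colouring of $\Z^2$ (see \cite{CK}). Thus the simplest aperiodic tile sets are necessarily hierarchical. Precisely, if an aperiodic set of Wang tiles has $O(n^2)$ blocks of size $n\times n$, then its repetitive tilings form finitely many hulls, and each is a substitution hull up to shape (Cor.\,\ref{wang}). Their cluster frequencies are algebraic numbers (Cor.\,\ref{freq}). We also show that any local rules which admit a non-periodic linearly repetitive set admit a substitution set up to shape (Th.\,\ref{exist}).

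A change of shape may alter the spectrum. We show that it does not when the Meyer property holds uniformly over all scales. This answers Lee's question for such sets (see Th.\,\ref{model}).

\medskip
\noindent{\em {\bf Theorem B.} Let $\Lam$ be non-periodic, linearly repetitive, determined by local rules, and uniformly Meyer. Then its hull is topologically conjugate to the hull of a primitive substitution Delone multi-colour set, and $\Lam$ has pure point spectrum if and only if it is an inter model multi-colour set.}

\medskip
\noindent We do not know whether the uniform Meyer condition can be weakened to the ordinary one.

The closest earlier results recognize a substitution from the finiteness of a family of derived objects. This idea is due to Durand \cite{Du} for sequences, and was carried over to tilings in \cite{Pr}, \cite{PS} and \cite{So2}. There the hypothesis is that the derived {\em tilings} are finite in number. Linear repetitivity gives much less, namely that their {\em local combinatorial types} are finite in number. A finiteness of this kind was used in \cite{CDP} to bound the number of factors. Our main observation is that local rules close the gap. If two scales have the same local type, then the whole configuration seen at one scale can be transplanted to the other. The result obeys the rules, and so lies in the original hull. We describe shapes by closed cochains, as in \cite{SW} and \cite{CS}, and the passage from a locally derivable inflation to a substitution Delone set follows the idea of \cite{So2}.

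In Sec.\,\ref{markers} we place markers at every scale and construct the transplantation. In Sec.\,\ref{low} we prove the equivalences in Theorem A. In Sec.\,\ref{subst} we find a shape on which the transplantation acts linearly, and obtain the substitution. Theorem B is proved in Sec.\,\ref{intermodel}, and the last section lists some questions.

\section{Preliminaries}\label{prelim}

\subsection{Delone multi-colour sets}

A subset of $\R^d$ is {\em $t$-separated} if distinct points of it are at least $t$ apart, and {\em $t$-dense} if every point of $\R^d$ is within $t$ of it. We write $B_R$ for the closed ball of radius $R$ about $0$. A {\em Delone multi-colour set} $\Lam$ is a Delone set each of whose points has one of finitely many colours, and $\Lam_i$ is the set of points of colour $i$. Equalities and inclusions of coloured sets always respect colours. We call $\Lam$ {\em non-periodic} if $\Lam+v=\Lam$ implies $v=0$.

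The {\em $R$-cluster centred at} $x\in\Lam$ is
\[ \Lam[x,R]=(\Lam-x)\cap B_R .\]
Let $N(R)$ be the number of distinct $R$-clusters. Let $M(R)$ be the infimum of the $M$ for which every ball of radius $M$ contains a centre of every $R$-cluster. We say that $\Lam$ has {\em finite local complexity} (FLC) if $N(R)$ is always finite, that it is {\em repetitive} if in addition $M(R)$ is always finite, and that it is {\em linearly repetitive} if $M(R)=O(R)$. It is {\em repulsive} if there is $c>0$ such that distinct centres of the same $R$-cluster are at least $cR$ apart, for every $R$.

The {\em hull} $X_\Lam$ of a repetitive set consists of the sets with the same clusters as $\Lam$. In the usual local topology it is compact, and the translation action on it is minimal. If $\Lam$ is linearly repetitive, the action is uniquely ergodic \cite{LP}. We say that $\Lam$ has {\em pure point spectrum} if the associated $L^2$-space is spanned by eigenfunctions.

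The next lemma is well known (see \cite{So1} and \cite{Len}).

\begin{lemma}\label{lr}
If $\Lam$ is non-periodic and linearly repetitive, then $N(R)=O(R^d)$ and $\Lam$ is repulsive.
\end{lemma}

\pf Every $R$-cluster has a centre in $B_{M(R)+1}$, which gives the first claim. Let $\Lam[x,R]=\Lam[y,R]$ with $v=y-x\ne0$, and suppose that $M(|v|)<R$. Every $|v|$-cluster has a centre $z$ within $R$ of $x$. For such $z$ the point $z+v$ lies in $\Lam$ and has the colour of $z$. This can be seen in $\Lam[z,|v|]$, so $\Lam+v\subset\Lam$. Exchanging $x$ and $y$ gives $\Lam+v=\Lam$, a contradiction. Hence $R\le M(|v|)=O(|v|)$. \qed

\subsection{Local rules and deformations}

A non-empty coloured set {\em obeys the $r$-rules of} $\Lam$ if each of its $r$-clusters is an $r$-cluster of $\Lam$.

\begin{defi}{\em A repetitive set $\Lam$ is {\em determined by local rules} if there is $r$ such that every repetitive Delone multi-colour set obeying the $r$-rules of $\Lam$ belongs to $X_\Lam$.}
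\end{defi}

This is weaker than having perfect local rules, where the same is required of all sets obeying the rules. It allows the rules to admit defective, non-repetitive configurations.

A set $\Gam$ is {\em locally derivable} from $\Lam$ if there is $s$ such that, for $p\in\R^d$, the set $(\Lam-p)\cap B_s$ determines whether $p\in\Gam$ and with which colour. If each set is locally derivable from the other, they are {\em mutually locally derivable} (MLD).

\begin{defi}{\em Let $\Gam$ have FLC and let $0<\e<1$. A map $h:\Gam\to\R^d$ is an {\em $\e$-deformation} if
\begin{itemize}
\item[(i)] $|h(y)-h(x)-(y-x)|\le\e|y-x|$ for all $x,y\in\Gam$;
\item[(ii)] for every $t$ there is $s$ such that, when $|y-x|\le t$, the vector $h(y)-h(x)$ is determined by $y-x$ and $\Gam[x,s]$; and the same holds for $h^{-1}$ on $h(\Gam)$.
\end{itemize}
The point $h(x)$ is given the colour of $x$.}
\end{defi}

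By Kirszbraun's theorem $h-{\rm id}$ extends to an $\e$-Lipschitz map of $\R^d$. So $h$ extends to a homeomorphism of $\R^d$ satisfying (i). In particular, if $\Gam$ is $t$-dense then $h(\Gam)$ is $(1+\e)t$-dense. Deformations and local derivations preserve repetitivity.

\subsection{Substitutions and model sets}

A Delone multi-colour set $\Gam$ is a {\em substitution Delone multi-colour set} if there are an expansive linear map $Q$ and finite sets $\Dk_{ij}$ such that
\[ \Gam_i=\bigcup_j\,(Q\Gam_j+\Dk_{ij}) \]
for all $i$, where the unions are disjoint. For a point $x$ of colour $j$, let $\Phi(x)$ consist of the points $Qx+\Dk_{ij}$, with colour $i$, for all $i$. We extend $\Phi$ to coloured sets by taking unions. The set $\Gam$ is {\em primitive} if the matrix $(\sharp\Dk_{ij})$ is primitive. A cluster is {\em legal} if a translate of it lies in some $\Phi^k(x)$.

\begin{defi}\label{shape}{\em A repetitive set $\Lam$ is a {\em substitution set up to shape} if for every $\e\in(0,1)$ there are
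\begin{itemize}
\item[(i)] a primitive substitution Delone multi-colour set $\Gam$ with FLC, all of whose clusters are legal, and whose expansion satisfies $\|\lambda^{-1}Q-I\|\le\e$ for some $\lambda>1$;
\item[(ii)] an $\e$-deformation $h$ such that $h(\Gam)$ is MLD with an element of $X_\Lam$.
\end{itemize}}
\end{defi}

A Delone set $\Lam$ is a {\em Meyer set} if $\Lam-\Lam$ is uniformly discrete. This property passes to $\Lam+F$ for finite $F$, and to relatively dense subsets \cite{Lag}. A {\em cut and project scheme} is given by a locally compact Abelian group $H$ and a lattice in $\R^d\times H$ which projects injectively to $\R^d$ and densely to $H$. For $W\subset H$, let $\Lam(W)$ be the projection to $\R^d$ of the lattice points in $\R^d\times W$. An {\em inter model set} has a translate lying between $\Lam(W^\circ)$ and $\Lam(W)$, where $W=\overline{W^\circ}$ is compact and non-empty. In an {\em inter model multi-colour set}, every colour class is of this kind for a common scheme.

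The following results are used only in Sec.\,\ref{intermodel}.

\begin{theorem}\label{lee}
Let $\Gam$ be a primitive substitution Delone multi-colour set with FLC whose clusters are all legal.
\begin{itemize}
\item[(a)] {\em \cite{Lee}} The following are equivalent: $\Gam$ has pure point spectrum; $\Gam$ is an inter model multi-colour set; $\Gam$ admits an {\em algebraic coincidence}, that is, $\xi+Q^k\bigcup_j(\Gam_j-\Gam_j)\subset\Gam_i$ for some $k$, $i$ and $\xi\in\Gam_i$.
\item[(b)] {\em \cite{LS}} If the eigenvalues of $X_\Gam$ are relatively dense, then $\Gam$ is a Meyer set.
\end{itemize}
\end{theorem}

\begin{theorem}\label{auj}
Let $\Lam$ be a repetitive Delone multi-colour set whose underlying set is a Meyer set.
\begin{itemize}
\item[(a)] {\em \cite{St}, \cite{KS}} The eigenvalues of $X_\Lam$ are relatively dense.
\item[(b)] {\em \cite{Au}} $\Lam$ is an inter model multi-colour set if and only if $X_\Lam$ is almost automorphic, that is, the map onto its maximal equicontinuous factor has a one-point fibre.
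\end{itemize}
\end{theorem}

\section{Markers and change of scale}\label{markers}

\noindent Throughout this section $\Lam$ is repetitive and repulsive, and $N(R)=O(R^d)$.

\subsection{Markers}

\begin{lemma}\label{mark}
There is a constant $K_0\ge1$ such that for every large $R$ there is an $R$-separated and $4R$-dense set $\Lam_R\subset\Lam$, membership of $x$ in which is determined by $\Lam[x,K_0R]$. For each fixed $K\ge K_0$, the number of clusters $\Lam[x,KR]$ with $x\in\Lam_R$ is bounded independently of $R$.
\end{lemma}

\pf Choose $a\ge1$ so that distinct centres of the same $aR$-cluster are more than $2R$ apart. For large $R$, the set $\Lam$ is $R$-dense and every ball of radius $R/3$ contains at least $cR^d$ of its points, with $c>0$ fixed.

We select $aR$-clusters $P_1,P_2,\dots$, and write $O_j$ for the set of centres of $P_j$. The only requirement is that $P_j$ has a centre $x_j$ at distance more than $2R$ from $O_1\cup\dots\cup O_{j-1}$. Let $y\in\Lam$ be within $R$ of $x_j$. The cluster $\Lam[y,(a+1)R]$ determines $j$, as the least $i$ for which $O_i$ meets $y+B_R$. It also determines $x_j-y$, since $x_j$ is the only point of $O_j$ in that ball. So if $J$ clusters have been selected, then $JcR^d\le N((a+1)R)$. The selection therefore stops after a bounded number $J$ of steps, and then every point of $\Lam$ is within $2R$ of $\bigcup O_j$.

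Keep all of $O_1$. For $j=2,\dots,J$ in turn, keep the points of $O_j$ which are at distance at least $R$ from all points kept earlier. The resulting set $\Lam_R$ is $R$-separated and $4R$-dense, and membership in it is determined by the cluster of radius $(a+J)R$.

Finally, let $x\in\Lam_R$ and let $y\in\Lam$ be within $R/3$ of $x$. Then $\Lam[y,(K+1)R]$ determines $x-y$ and $\Lam[x,KR]$. Hence there are at most $N((K+1)R)/(cR^d)$ clusters of the latter kind. \qed

\medskip
We call the points of $\Lam_R$ {\em markers} at scale $R$. The same local test defines markers in any other coloured set. From now on we put
\[ \rho=40,\qquad K=K_0+\rho+1, \]
and we colour a marker $x$ by the cluster $\Lam[x,KR]$.

\subsection{Types and shapes}

Consider the coloured set $R^{-1}\Lam_R$. An {\em edge} is an ordered pair $(x,y)$ of its points with $|x-y|<\rho$. A {\em triangle} is an ordered triple any two of whose points form an edge. The colour of $x$ determines the list of vectors $y-x$ of the edges at $x$. Number the colours, and for each colour number the vectors in this list.

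The {\em label} of an edge $(x,y)$ is $e=(c,j,c')$, where $c$ and $c'$ are the numbers of the colours of $x$ and $y$, and $j$ is the number of $y-x$. The label of a triangle $(x,y,z)$ is the triple of labels of $(x,y)$, $(y,z)$ and $(x,z)$. The {\em type} of the scale $R$ is the pair $(E,\Tk)$ formed by the sets of edge labels and triangle labels that occur. Its {\em shape} is the map $f:E\to B_\rho$ which sends the label of $(x,y)$ to $y-x$.

By Lemma \ref{mark} there are only finitely many types. Let $0<\eta\le1/100$. By compactness, every sequence of scales tending to infinity has a subsequence $R_1<R_2<\cdots$ with a common type $(E,\Tk)$ whose shapes satisfy
\begin{equation}\label{close}
f_m\to f_\infty,\qquad \|f_m-f_{m'}\|\le\eta\quad\text{for all } m,m'.
\end{equation}
Here $\|\cdot\|$ is the maximum over $E$. We fix such an {\em $\eta$-sequence} and take $R_1$ as the unit of length. Markers at scale $R_m$ are said to be of {\em level} $m$, and $P_m(c)$ denotes the $KR_m$-cluster with number $c$.

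Define the finite-dimensional space
\[ Z=\{u:E\to\R \;:\; u(e)+u(e')=u(e'')\ \text{for all}\ (e,e',e'')\in\Tk\}. \]
All $f_m$, including $f_\infty$, belong to $Z^d$. Let $\Yk$ be the class of sets which obey the $(K+\rho)$-rules of $\Lam$. For $\Lam'\in\Yk$, let $G(\Lam')$ be its coloured set of level $1$ markers. We put $G=G(\Lam)$.

\begin{lemma}\label{pot}
Let $\Lam'\in\Yk$ and $G'=G(\Lam')$.
\begin{itemize}
\item[(a)] $G'$ is $1$-separated, $4$-dense and MLD with $\Lam'$. Its edges and triangles have labels in $E$ and $\Tk$. At a point of colour $c$, every vector in the list of $c$ gives an edge.
\item[(b)] Every $u$ in $Z$ or $Z^d$ has a {\em potential} $\wt u$ on $G'$, unique up to a constant, such that $\wt u(y)-\wt u(x)=u(e)$ for each edge $(x,y)$ with label $e$. It satisfies $|\wt u(y)-\wt u(x)|\le2\|u\|\,|y-x|$ for all $x,y\in G'$.
\item[(c)] If $g\in Z^d$ and $\|g-f_1\|\le2\eta$, then $\wt g$ is a $4\eta$-deformation of $G'$.
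\end{itemize}
\end{lemma}

\pf (a) Every point of $\Lam'$ has a marker within distance $4$, so $G'$ is non-empty. The coloured $\rho$-neighbourhood of any point of $G'$ occurs in $G$. Suppose that $p$ is at distance $t>4$ from $G'$, and that $x$ is a nearest point. Let $p'$ lie on the segment $[x,p]$ at distance $\min(t,5)$ from $x$. The neighbourhood of $x$ contains a marker within $4$ of $p'$, and this marker is nearer to $p$ than $x$ is. So $G'$ is $4$-dense. The other claims now follow from the definitions.

(b) The open balls of radius $\rho/2$ about the points of $G'$ cover $\R^d$. Two of them meet exactly when their centres form an edge. If three have a common point, their centres form a triangle. So $u$ defines a \v Cech $1$-cocycle on this cover. It is a coboundary, because $\R^d$ is simply connected and the balls are connected. To get the estimate, divide $[x,y]$ into at most $2|y-x|$ pieces of length at most $10$, and replace each point of division by a nearest marker. This gives a chain of edges from $x$ to $y$ which stays within $4$ of the segment.

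(c) The identity is a potential of $f_1$, so (b) applied to $g-f_1$ gives condition (i). Two points of $\wt g(G')$ at distance at most $30$ come from an edge. The label of that edge can be read from their colours and their difference, since distinct vectors in the list of a colour are at least $1$ apart and $g$ moves each by at most $2\eta$. Chains of edges then give (ii). \qed

\subsection{Transplantation}

The following proposition rebuilds at level $m$ any configuration that is seen at level $1$.

\begin{prop}\label{trans}
Let $\Lam'\in\Yk$ and $m\ge1$, and put $S=R_m\wt f_m(G(\Lam'))$. There is a coloured set $\Lam''$, locally derivable from $S$, such that
\[ \Lam''[s,KR_m]=P_m(c)\quad\text{for every $s\in S$ of colour $c$}. \]
It obeys the $(K-5)R_m$-rules of $\Lam$, and its coloured set of level $m$ markers is $S$. If $\Lam'$ is repetitive, so is $\Lam''$.
\end{prop}

\pf Write $R=R_m$. By Lemma \ref{pot}, $S$ is $5R$-dense. Let $s\in S$ have colour $c$. For each $p$ with $|p-s|\le KR$, the set $s+P_m(c)$ makes a prediction: either $p$ is absent, or it is present with a certain colour. We show that the prediction does not depend on $s$.

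If $|s-s'|\le30R$, then $s$ and $s'$ come from an edge with some label $e\in E$, and $s'-s=Rf_m(e)$. The label $e$ also occurs among the level $m$ markers of $\Lam$. So the predictions of $s$ and $s'$ agree wherever both are made.

Now let $15R<|p-s|\le KR$. Choose $s'\in S$ within $5R$ of the point of $[s,p]$ at distance $10R$ from $s$. Then $|s-s'|\le15R$ and $|p-s'|\le|p-s|-5R$, so $s'$ makes the same prediction at $p$ as $s$. Repeating this step, we reach a point of $S$ within $15R$ of $p$. Any two such points are within $30R$ of each other, and so they agree.

Let $\Lam''$ be the set described by the predictions. It has the stated clusters at the points of $S$. It obeys the $(K-5)R$-rules because $S$ is $5R$-dense. Each $s\in S$ is a level $m$ marker of $\Lam''$ of the correct colour. Conversely, any level $m$ marker is within $5R$ of some $s\in S$, say of colour $c$. Its displacement from $s$ is then $R$ times a vector in the level $m$ list of $c$. By Lemma \ref{pot}(a) it belongs to $S$. The last assertion holds because $\Lam''$ is obtained from $\Lam'$ by local derivations, a deformation and a dilation. \qed

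\medskip
We call $\Lam''$ the {\em transplant} of $\Lam'$ to level $m$. It is defined up to translation.

\section{Low complexity to linear repetitivity}\label{low}

\begin{prop}\label{tolr}
Let $\Lam$ be repetitive and repulsive, with $N(R)=O(R^d)$. If $\Lam$ is determined by local rules, then it is linearly repetitive.
\end{prop}

\pf Otherwise there is an $\eta$-sequence with $M(R_m)/R_m\to\infty$. Choose $M_0$ so that every ball of radius $M_0$ contains points of $G$ of all colours. Let $\Lam''$ be the transplant of $\Lam$ to level $m$. It is repetitive and obeys the $(K-5)R_m$-rules, so $\Lam''\in X_\Lam$ for large $m$.

Every ball of radius $2M_0R_m$ contains level $m$ markers of $\Lam''$ of all colours. Every $R_m$-cluster of $\Lam$ occurs in some $P_m(c)$, centred within $4R_m$ of the origin. The function $M$ is the same for all elements of the hull. Hence $M(R_m)\le(2M_0+4)R_m$, a contradiction. \qed

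\medskip
In the plane, repulsion follows from the bound on the complexity. The proof is a quantitative form of the familiar argument that Wang tiles which tile with one period also tile with two.

\begin{prop}\label{plane}
Let $\Lam$ be a Delone multi-colour set in $\R^2$ with $N(R)\le CR^2$ for $R\ge1$. Let $r\ge1$, and suppose that no Delone multi-colour set with two independent periods obeys the $r$-rules of $\Lam$. Then $\Lam$ is repulsive, with a constant depending only on $C$, $r$ and the separation and covering radius of $\Lam$.
\end{prop}

\pf All constants below depend only on these data. Let $\Lam$ be $\ell_0$-separated. After a rigid motion, we must show that $\Lam[0,R]=\Lam[v,R]$ with $v=(\ell,0)$ and $\ell\ge\ell_0$ implies $R=O(\ell)$. We may assume that $R$ is at least $10\ell$ and exceeds a large constant.

On the band $|p_2|\le R/2$ there is a $v$-periodic set $\Lam^\circ$ which agrees with $\Lam$ on the square $|p_1|,|p_2|\le R/2$. Let
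\[ F=\{z\in\Lam: 0\le z_1<\ell,\ |z_2|\le R/4\}. \]
The rectangle $|p_1|\le R/2$, $|p_2|\le R/4$ contains at least a constant times $R^2$ points of $\Lam$. By periodicity,
\begin{equation}\label{lower}
\sharp F\ge c\,\ell R .
\end{equation}
For $z\in F$ consider the infinite strip
\[ \Sigma(z)=(\Lam^\circ-z)\cap\{|p_2|\le r\}, \]
and let $q(z)\in[\ell_0,\ell]$ be its least horizontal period.

First, we claim that $\Sigma(z)=\Sigma(z')$ implies $z_2=z_2'$. Suppose instead that $z_2<z_2'$, and put $w=z'-z$. Let $\Gam$ be the $w$-periodic set which agrees with $\Lam^\circ$ on the band $z_2\le p_2<z_2'$. Equality of the two strips says that $\Lam^\circ$ looks the same at $p$ and at $p+w$ whenever $|p_2-z_2|\le r$. So $\Gam$ agrees with $\Lam^\circ$ on the wider band $z_2-r\le p_2\le z_2'+r$. Therefore $\Gam$ obeys the $r$-rules of $\Lam$. It has the independent periods $v$ and $w$, which is excluded. This proves the claim. It follows that if $\Sigma(z)=\Sigma(z')$, then $z'-z$ is a horizontal period of $\Sigma(z)$. So at most $\ell/q(z)$ points of $F$ have the strip $\Sigma(z)$.

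Second, two functions on $\R$ with periods $q$ and $q'$ which agree on an interval $[a,a+q+q']$ are equal. Indeed, the first takes the same value at $t$ and $t+q'$ for $t\in[a,a+q]$, hence for all $t$. So both have period $q'$, and they agree on a full period. Consequently, for $\ell_0\le s\le\ell$, the strip of a point with $q(z)\le s$ is determined by $\Lam[z,s+r]$.

Thus the number of $z\in F$ with $s/2<q(z)\le s$ is at most
\[ \frac{2\ell}{s}\,N(s+r)\le C'\ell s. \]
Summing over $s=\ell,\ell/2,\ell/4,\dots$ with $s\ge \ell_0$ gives $\sharp F\le2C'\ell^2$. By (\ref{lower}), $R=O(\ell)$. \qed

\section{Linear repetitivity to substitutions}\label{subst}

\noindent In this section $\Lam$ is non-periodic and linearly repetitive. By Lemma \ref{lr}, the constructions of Sec.\,\ref{markers} apply. We fix an $\eta$-sequence and keep the notation introduced there.

\subsection{A self-affine shape}

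\begin{lemma}\label{slope}
For each $u\in Z$ there is a linear functional $L(u)$ on $\R^d$ such that, as $t\to\infty$,
\[ \sup\{|\wt u(y)-\wt u(x)-L(u)(y-x)| : x,y\in G,\ |y-x|\le t\}=o(t). \]
\end{lemma}

\pf Take a smooth compactly supported function $\theta\ge0$ which is positive on $B_4$, and put
\[ \psi(p)=\frac{\sum_{x\in G}\wt u(x)\,\theta(p-x)}{\sum_{x\in G}\theta(p-x)} .\]
Then $\psi-\wt u$ is bounded on $G$. The gradient $\nabla\psi(p)$ involves only differences of $\wt u$ near $p$, so it is a continuous function of $G-p\in X_G$. By unique ergodicity, its averages over large cubes converge to a constant $L(u)$, uniformly in the position of the cube. The functions $p\mapsto t^{-1}(\psi(p_0+tp)-\psi(p_0))$ are uniformly Lipschitz. Let $t\to\infty$, with $p_0$ varying arbitrarily. The gradient of any locally uniform limit has average $L(u)$ over every cube. So the limit is $L(u)$, and the lemma follows. \qed

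\medskip
For $g\in Z^d$ we regard $L(g)$ as a $d\times d$ matrix. We have $L(f_1)=I$ and $\|L(g)-I\|\le2\|g-f_1\|$.

For $p\in\R^d$ let $b(p)$ be the nearest level $1$ marker. Here and below, ties are broken by the lexicographic order of the displacements. Given $e\in E$, choose level $m$ markers $x,y$ of $\Lam$ which form an edge with label $e$, and put
\begin{equation}\label{defA}
(A_mu)(e)=\wt u(b(y))-\wt u(b(x)),\qquad u\in Z.
\end{equation}
The right side is a sum along a chain of level $1$ edges lying within $\rho R_m+8$ of $x$. Since $K\ge\rho+1$, for large $m$ it is determined by $\Lam[x,KR_m]$ and $y-x$. So it depends only on $e$. Every label in $\Tk$ occurs at level $m$, so $A_mu\in Z$. Thus $A_m$ is a linear operator on $Z$. It acts coordinatewise on $Z^d$.

\begin{lemma}\label{eigen}
For large $m$, the spectral subspace of $A_m/R_m$ belonging to the disc $|z-1|\le1/2$ has dimension $d$. It is spanned by the coordinates of some $f^*\in Z^d$, and there is a real $d\times d$ matrix $Q$ such that
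\[ A_mf^*=Qf^*,\qquad \|f^*-f_1\|\le2\eta,\qquad \|Q/R_m-I\|\le3\eta. \]
\end{lemma}

\pf In (\ref{defA}) we have $b(y)-b(x)=R_mf_m(e)+O(1)$. By Lemma \ref{slope}, $A_m/R_m$ converges to the operator
\[ \Pi u=L(u)\circ f_\infty. \]
Let $B=L(f_\infty)$, so that $\|B-I\|\le2\eta$ and $\Pi f_\infty=Bf_\infty$. Since $B$ is invertible, $Z$ is the direct sum of $\ker L$ and the $d$-dimensional span of the coordinates of $f_\infty$. The operator $\Pi$ vanishes on the first summand. On the second, its eigenvalues are within $2\eta$ of $1$.

The spectral projections of $A_m/R_m$ for the disc are real, and they converge to the projection onto the second summand. Let $f^*$ be the image of $f_\infty$ under the $m$-th projection. For large $m$ its coordinates form a basis of an invariant subspace, so $A_mf^*=Qf^*$ for some real $Q$. As $m\to\infty$ we have $f^*\to f_\infty$ and $Q/R_m\to B$. \qed

\subsection{Construction of the substitution}

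We now fix a large $m$, with $f^*$ and $Q$ as in Lemma \ref{eigen}. Then $Q$ is expansive, and $\|Q^{-1}\|\le2/R_m$. For $\Lam'\in\Yk$ let $\Gam(\Lam')=\wt f^*(G(\Lam'))$. Let $\Yk^*$ be the class of all translates of these sets.

Call a level $1$ marker a {\em child} of its nearest level $m$ marker. For a level $m$ marker $x\in\Lam$ of colour $c$, put
\[ \Dk_{ic}=\{\wt f^*(z)-\wt f^*(b(x)) : z\ \text{is a child of $x$ of colour $i$}\}. \]
The children of $x$ lie within $4R_m$ of $x$, and the competing level $m$ markers lie within $8R_m$. So $\Dk_{ic}$ depends only on $i$ and $c$, and $\Dk_{ic}\subset B_{5R_m}$. Let $\Phi$ be the substitution defined by $Q$ and the sets $\Dk_{ic}$.

\begin{lemma}\label{phi}
If $\Gam'\in\Yk^*$, then $\Phi(\Gam')\in\Yk^*$, and the sets $\Phi(y)$, $y\in\Gam'$, are disjoint. All points of $\Phi(\Gam')$ within $R_m/4$ of $Qy$ belong to $\Phi(y)$. There is $M_1$, independent of $m$, such that every $\Dk_{ic}$ meets $B_{M_1}$.
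\end{lemma}

\pf Let $\Gam'=\Gam(\Lam')$, and let $\Lam''$ be the transplant of $\Lam'$ to level $m$. Since $m$ is large, $\Lam''\in\Yk$. By Prop.\,\ref{trans}, its level $m$ markers are the points $s_x=R_m\wt f_m(x)$ with $x\in G(\Lam')$. On the ball of radius $KR_m$ about $s_x$, the set $\Lam''$ looks like $\Lam$ about a marker of the same colour. So for an edge $(x,y)$ of $G(\Lam')$ with label $e$, the potential of $f^*$ on $G(\Lam'')$ satisfies
\[ \wt f^*(b(s_y))-\wt f^*(b(s_x))=(A_mf^*)(e)=Qf^*(e). \]
We can therefore choose its additive constant so that
\[ \wt f^*(b(s_x))=Q\wt f^*(x)\quad\text{for all } x\in G(\Lam'). \]
The children of $s_x$ are then mapped by $\wt f^*$ onto $\Phi(\wt f^*(x))$. Each point of $G(\Lam'')$ is a child of exactly one $s_x$. Hence $\Phi(\Gam')=\Gam(\Lam'')$, with disjoint unions.

A point of $\Gam(\Lam'')$ within $R_m/4$ of $Q\wt f^*(x)$ comes from a point at distance less than $R_m/2$ from $s_x$. That point is a child of $s_x$, because the level $m$ markers are $R_m$-separated. The last assertion follows from the repetitivity of $G$. \qed

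\medskip
The next theorem does not assume that $\Lam$ is determined by local rules.

\begin{theorem}\label{exist}
Let $\Lam$ be non-periodic and linearly repetitive, and let $r>0$ and $0<\e<1$. There are a substitution Delone multi-colour set $\Gam$ as in Def.\,\ref{shape}{\em (i)} and an $\e$-deformation $h$ such that $h(\Gam)$ is MLD with a repetitive set obeying the $r$-rules of $\Lam$.
\end{theorem}

\pf Take an $\eta$-sequence with $\eta\le\e/5$ and $R_1\ge r$, so that all members of $\Yk$ obey the $r$-rules. Take $m$ so large that the preceding lemmas hold and $20+M_1\le R_m/4$. Choose a colour $c$ and $\delta\in\Dk_{cc}\cap B_{M_1}$, and let $y$ be the solution of $y=Qy+\delta$. We give $y$ the colour $c$. Then $y\in\Phi(y)$, so the sets $\Phi^k(y)$ increase. Put $\Gam=\bigcup_k\Phi^k(y)$ and $t_k=10\cdot2^k$.

We claim that for every $\Gam'\in\Yk^*$ containing $y$, and every $k\ge1$,
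\begin{equation}\label{fill}
\Phi^k(\Gam')\cap(y+B_{t_k})\subset\Phi^k(y).
\end{equation}
For $k=1$ this follows from Lemma \ref{phi}, since $|Qy-y|\le M_1$. Suppose that it holds for $k$, and let $z\in\Phi^{k+1}(\Gam')$ satisfy $|z-y|\le2t_k$. Write $z=Qx+\delta'$ with $x\in\Phi^k(\Gam')$ and $|\delta'|\le5R_m$. Then
\[ |x-y|\le\frac{2}{R_m}\,(2t_k+5R_m+M_1)\le t_k . \]
So $x\in\Phi^k(y)$ and $z\in\Phi^{k+1}(y)$. This proves the claim.

Fix one such $\Gam'$. Applying (\ref{fill}) to its iterates, we see that $\Phi^{k'}(\Gam')$ agrees with $\Gam$ on $y+B_{t_k}$ whenever $k'\ge k$. Write $\Phi^k(\Gam')=\Gam(\Lam^k)$, where $\Lam^k\in\Yk$ is translated so that the marker corresponding to $y$ is at the origin. The passage from $\Gam(\Lam^k)$ back to $\Lam^k$ is local, by a rule independent of $k$. So the sets $\Lam^k$ stabilize on every ball. Their limit $\wt\Lam$ belongs to $\Yk$, and $\Gam=\Gam(\wt\Lam)$.

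Thus $\Gam$ is a Delone multi-colour set with FLC. It satisfies $\Phi(\Gam)=\Gam$, with disjoint unions by Lemma \ref{phi}. It is primitive because every $\Dk_{ic}$ is non-empty, and its clusters are legal by construction. The points $x\in\Gam$ of colour $c$ are relatively dense. For each of them, (\ref{fill}) applied to $\Gam-x+y$ shows that
\[ \Gam[\,y+Q^k(x-y),\,t_k]=\Gam[y,t_k]. \]
So $\Gam$ is repetitive. Finally, let $h$ be the inverse of $\wt f^*:G(\wt\Lam)\to\Gam$. By Lemma \ref{pot} it is a $5\eta$-deformation, and $h(\Gam)$ is MLD with $\wt\Lam$. In particular $\wt\Lam$ is repetitive. \qed

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $\Lam$ be a non-periodic repetitive Delone multi-colour set in $\R^d$ which has FLC and is determined by local rules. Then {\em (1)} and {\em (2)} are equivalent, and for $d=2$ they are equivalent to {\em (3)}:
\begin{itemize}
\item[(1)] $\Lam$ is linearly repetitive;
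\item[(2)] $N(R)=O(R^d)$ and $\Lam$ is repulsive;
\item[(3)] $N(R)=O(R^2)$.
\end{itemize}
When they hold, $\Lam$ is a substitution set up to shape.
\end{theorem}

\pf Let $\Lam$ be determined by its $r$-rules, where $r\ge 1$.
\begin{itemize}
\item[] $(1)\Leftrightarrow(2)$ follows from Lemma \ref{lr} and Prop.\,\ref{tolr}.
\item[] $(2)\Leftrightarrow(3)$ for $d=2$ follows from Prop.\,\ref{plane}. Indeed, a set with two independent periods which obeyed the $r$-rules would be repetitive. It would then lie in $X_\Lam$, and $\Lam$ would be periodic.
\end{itemize}
If (1) holds, the repetitive set given by Th.\,\ref{exist} lies in $X_\Lam$. \qed

\medskip
A tiling by Wang tiles is a colouring of $\Z^2$ subject to nearest-neighbour rules. A finite set of Wang tiles is {\em aperiodic} if it admits tilings, but none with two independent periods.

\begin{cor}\label{wang}
Suppose that the tilings by an aperiodic set of Wang tiles contain altogether $O(n^2)$ different $n\times n$ blocks. Then the repetitive tilings form finitely many hulls. Each repetitive tiling is linearly repetitive and is a substitution set up to shape.
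\end{cor}

\pf A set obeying the $2$-rules of a tiling is a translate of a tiling. So Prop.\,\ref{plane} shows that all tilings are repulsive, with a common constant. In particular they are non-periodic, and each has at least $cR^2$ different $R$-clusters for large $R$, with a common $c>0$. Distinct hulls of repetitive tilings are disjoint compact sets, so they share no $R$-cluster once $R$ is large. The bound on the number of blocks therefore bounds the number of hulls. For large $r$, the $r$-rules of one of these hulls exclude the others. So each is determined by local rules, and Th.\,\ref{main} applies. \qed

\begin{cor}\label{freq}
If the equivalent conditions of Th.\,\ref{main} hold, then all ratios of frequencies of clusters of $\Lam$ lie in a single number field.
\end{cor}

\pf For large $s$, the cluster $\Gam[x,s]$ determines $\Gam[z,s]$ for each $z\in\Phi(x)$. So $\Phi$ induces a non-negative integer matrix indexed by the $s$-clusters. It is primitive, by (\ref{fill}) and repetitivity. The vector of frequencies of the $s$-clusters is its Perron--Frobenius eigenvector, with eigenvalue $|\det Q|$. So their ratios lie in $\Q(|\det Q|)$. The deformation is asymptotically linear by Lemma \ref{slope}, and hence multiplies all frequencies by one constant. By local derivability, the frequency of a cluster of $\Lam$ is a finite sum of the deformed frequencies. \qed

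\medskip
In particular, a minimal planar shift of finite type which simulates a Sturmian subshift of transcendental slope, as in \cite{DR}, cannot have quadratic complexity.

\section{Substitutions to inter model sets}\label{intermodel}

\noindent Let $\Xi_R$ be the set of return vectors of the $R$-clusters,
\[ \Xi_R=\{y-x : x,y\in\Lam,\ \Lam[x,R]=\Lam[y,R]\}. \]

\begin{defi}{\em A repetitive set $\Lam$ is {\em uniformly Meyer} if, for every $s>0$,
\[ \sup_{R\ge1}\ \sharp\big((\Xi_R-\Xi_R)\cap B_{sR}\big)<\infty .\]}
\end{defi}

Such a set is a Meyer set. Indeed, $\Xi_1$ is uniformly discrete, so the centres of one $1$-cluster form a Meyer set, and finitely many translates of it cover $\Lam$. By unique composition \cite{So1}, the condition holds for non-periodic self-similar tilings with the Meyer property, such as the Penrose tilings.

\begin{prop}\label{conj}
Let $\Lam$ be non-periodic, linearly repetitive, determined by local rules and uniformly Meyer. Then $X_\Lam$ is topologically conjugate to $X_\Gam$, where $\Gam$ is a primitive substitution Delone multi-colour set with FLC whose clusters are all legal.
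\end{prop}

\pf We show that $f^*$ can be chosen to differ from a linear image of $f_1$ by a cochain with bounded potential. Take an $\eta$-sequence with $R_1$ so large that the transplant of $\Lam$ to each level $m$ lies in $X_\Lam$. By Prop.\,\ref{trans}, $R_m\wt f_m(G)$ then has the same clusters as the set of level $m$ markers of $\Lam$. So the subspace $Z_b\subset Z$ of cochains with bounded potential is the same at all levels. Let $V$ be the span of $Z_b$ and the coordinates of $f_\infty$.

We first show that, along a subsequence, the coordinates of $f_m$ lie in $V$. Let $H$ be the group of functionals on $Z$ generated by the evaluations $u\mapsto u(e)$, $e\in E$. It is finitely generated. By a diagonal argument we may assume that, for each $w\in H$, the vector $w(f_m)$ is either zero for all large $m$ or non-zero for all large $m$. The elements of the first kind form a subgroup $H_0$. It is finitely generated, so it annihilates $f_m$ for all large $m$.

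Let $T$ be the set of points of $G$ of one colour. For $x,y,x',y'\in T$, the functional
\[ w(u)=\wt u(y)-\wt u(x)-\wt u(y')+\wt u(x') \]
belongs to $H$, and $R_mw(f_m)\in\Xi_{R_m}-\Xi_{R_m}$. Fix $s$, and consider finitely many such functionals which satisfy $|w(f_\infty)|<s$ and are pairwise incongruent modulo $H_0$. For large $m$ they give distinct points of $(\Xi_{R_m}-\Xi_{R_m})\cap B_{sR_m}$. By the uniform Meyer condition, the functionals of this form with $|w(f_\infty)|<s$ therefore fall into finitely many classes modulo $H_0$.

Now let $u\in Z$ be annihilated by $H_0$. For $p\in\R^d$ choose $x(p)\in T$ with $\wt f_\infty(x(p))$ nearest to $p$, and put $\psi(p)=\wt u(x(p))$. Take $s$ larger than four times the covering radius of $\wt f_\infty(T)$. The previous paragraph shows that
\[ \psi(p+q)-\psi(p)-\psi(q)+\psi(0) \]
is bounded. Hence $\lim_k2^{-k}\psi(2^kp)$ exists, is additive, and differs from $\psi$ by a bounded function. It is locally bounded, and so it is linear. Thus $\wt u$ is a linear function of $\wt f_\infty$ plus a bounded function, which means that $u\in V$.

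After discarding the first terms of the sequence, we may assume that the coordinates of every $f_m$ lie in $V$. The space $V/Z_b$ has dimension $d$, and the coordinates of $f_1$ form a basis of it. Comparing slopes gives $f_m\equiv L(f_m)f_1$ modulo $Z_b$. By (\ref{defA}) we have $A_mZ_b\subset Z_b$, and also
\[ A_mf_1\equiv R_mf_m\equiv R_mL(f_m)f_1 \pmod{Z_b}, \]
because $b(x)-x$ is bounded. So $V$ is invariant under $A_m$, and $A_m/R_m$ has $d$ eigenvalues within $2\eta$ of $1$ on $V/Z_b$. Therefore $V$ contains the whole $d$-dimensional spectral subspace of Lemma \ref{eigen}. Hence $f^*\equiv L(f^*)f_1$ modulo $Z_b$. Construct $\Gam$ as in Th.\,\ref{exist}, and then apply $L(f^*)^{-1}$ to both $f^*$ and $\Gam$. The set $\Gam$ remains a substitution set, and now $f^*-f_1$ has bounded potential.

The last step is the Gottschalk--Hedlund argument, used in this setting in \cite{KS}. For $G'\in X_G$, let $\varphi_{G'}$ be the potential of $f^*-f_1$, normalized so that each coordinate has supremum $0$. The oscillation of a coordinate is the same for all $G'$. Given $\delta>0$, some cluster contains two points at which this coordinate differs by more than the oscillation minus $\delta$. At the higher of these points it is within $\delta$ of $0$. This cluster occurs within a fixed distance of every point. So $\varphi_{G'}(x)$ is determined, up to $\delta$ in each coordinate, by a cluster of fixed radius about $x$. It follows that
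\[ G'\longmapsto\{x+\varphi_{G'}(x):x\in G'\} \]
is continuous and commutes with translations. It is injective, because the labelled edges, and hence $\varphi_{G'}$, can be recovered from the image. Its range is a compact minimal set containing a translate of $\Gam$, so it is $X_\Gam$. Finally, $X_G$ is conjugate to $X_\Lam$ because $G$ and $\Lam$ are MLD. \qed

\begin{theorem}\label{model}
Let $\Lam$ be a non-periodic linearly repetitive Delone multi-colour set which is determined by local rules and uniformly Meyer. Let $\Gam$ be as in Prop.\,\ref{conj}. Then the following are equivalent:
\begin{itemize}
\item[(1)] $\Lam$ has pure point spectrum;
\item[(2)] $\Gam$ admits an algebraic coincidence;
\item[(3)] $\Lam$ is an inter model multi-colour set.
\end{itemize}
\end{theorem}

\pf The set $\Lam$ is a Meyer set, so the common eigenvalues of $X_\Lam$ and $X_\Gam$ are relatively dense by Th.\,\ref{auj}(a). By Th.\,\ref{lee}(b), $\Gam$ is a Meyer set as well.
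\begin{itemize}
\item[] $(1)\Leftrightarrow(2)$ follows from Prop.\,\ref{conj} and Th.\,\ref{lee}(a).
\item[] $(2)\Leftrightarrow(3)$ follows from Th.\,\ref{lee}(a) and from Th.\,\ref{auj}(b), applied to both $\Gam$ and $\Lam$, since almost automorphy is preserved by conjugacy. \qed
\end{itemize}

\section{Further study}

\noindent Th.\,\ref{main} needs no Meyer condition, and Lee's theorem always applies to the substitution set $\Gam$ that it produces. The uniform Meyer condition enters only in carrying the conclusion back to $\Lam$. Does pure point spectrum of $\Lam$ by itself force the change of shape to be bounded? If so, every non-periodic linearly repetitive set which is determined by local rules and has pure point spectrum would have a hull conjugate to that of an inter model set.

Prop.\,\ref{plane} uses that a band with one period has only one remaining direction. For $d\ge3$, does the bound $N(R)=O(R^d)$ imply repulsion for non-periodic sets determined by local rules?

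The expansions obtained here are arbitrarily close to multiples of the identity, but we do not claim that they are similarities. For the product of a Penrose tiling and an Ammann--Beenker tiling in $\R^4$, the natural expansions never are. Can a similarity always be found in the plane?

Finally, the constructions of \cite{DR} show that local rules do not force a substitution in general. How slowly can $N(R)/R^2$ grow for a minimal aperiodic set of Wang tiles whose tilings have no substitution structure?

\end{document}
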